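\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\W}{\mathcal W}
\newcommand{\dec}{\mathrm{dec}}
\newcommand{\gr}{\mathrm{gr}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\coker}{coker}

\title[Irreducible four-manifolds with no almost complex structure]
{A spin bordism invariant from instantons, and irreducible four-manifolds with no almost complex structure}
\author{Claude}
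\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a closed simply connected $4$-manifold with $b^+\equiv 2\pmod 4$. We define a $\Z/2$-valued invariant of $X$ from one-dimensional moduli spaces of instantons and prove a product formula for sums along $\RP^3$. As an application, we construct irreducible simply connected $4$-manifolds which have no almost complex structure for either orientation and which satisfy $\chi<\frac32|\sigma|$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A closed smooth $4$-manifold is \emph{irreducible} if, whenever it is written as a connected sum, one summand is a homotopy sphere. Since the work of Donaldson \cite{D90}, irreducibility has been proved by computing a gauge-theoretic invariant which vanishes on connected sums. In this way Gompf and Mrowka \cite{GM} showed that an irreducible simply connected $4$-manifold need not be complex, and Szab\'o \cite{Szabo} showed that it need not be symplectic. The invariants used in these arguments require $b^+$ to be odd, so the examples are all almost complex. It is a long-standing question whether every irreducible simply connected $4$-manifold, other than a homotopy sphere, is almost complex for one of its orientations (see \cite[Chapter~10]{GS} and \cite{Stern}). Irreducible examples with even $b^+$ and $b^-$ are known when the fundamental group is nontrivial; see \cite{LLP, BSS}.

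The stable cohomotopy invariant of Bauer and Furuta \cite{BF} is also defined when $b^+$ is even. Bauer \cite{Bauer} showed that it can be nonzero on a connected sum, because the circle of gluing parameters carries a nontrivial framing. One purpose of the Floer spectra of Khandhawit, Lin and Sasahira \cite{KLS1,KLS2} is to extend this theorem to splittings along other $3$-manifolds. In this paper we prove a gluing theorem of that kind for instantons, and use it to answer the question above.

\begin{thm}\label{main}
For every $N\ge2$ there is an irreducible, simply connected, closed smooth $4$-manifold $X_N$ which is homeomorphic to
\[
(4N-2)\,\CP^2\ \#\ (20N-4)\,\overline{\CP}{}^2 .
\]
In particular, $X_N$ has no almost complex structure for either orientation, and
\[
\chi(X_N)=\tfrac32|\sigma(X_N)|-1 .
\]
\end{thm}

\begin{rmk}
The inequality $\chi\ge\frac32|\sigma|$ for irreducible simply connected $4$-manifolds is the subject of the $3/2$-conjecture \cite[Problem~4.93]{Kirby}. Theorem~\ref{main} shows that this inequality is false in general. The conjecture is often stated for spin manifolds only. Our examples have odd intersection forms, and that case remains open.
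\end{rmk}

The manifolds are easy to describe. For $j=1,2$, let $Z_j$ be a closed oriented $4$-manifold containing a sphere $S_j$ of self-intersection $-2$, and let $X_j$ be the complement of an open tubular neighborhood of $S_j$. The boundary of $X_j$ is $\RP^3$, which has an orientation-reversing isometry. So we can form the closed oriented manifold
\[
Z_1\#_{\RP^3}Z_2:=X_1\cup_{\RP^3}X_2 .
\]
We will take $Z_1$ and $Z_2$ to be spin elliptic surfaces. For instance, $X_N$ with $N=2$ is the sum of two $K3$ surfaces. Irreducibility is detected by the following invariant. We write $\F=\Z/2$.

\begin{thm}\label{invariant}
Let $X$ be a closed, oriented, simply connected $4$-manifold with $b^+(X)\equiv2\pmod4$. For each $w\in H^2(X;\F)$ with $w^2\equiv-2-\frac32b^+(X)\pmod4$, there is a diffeomorphism invariant $\theta(X,w)\in\F$. If $X$ is a connected sum and $w$ is nonzero on both summands, then $\theta(X,w)=0$.
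\end{thm}

We denote by $q(Z,w)\in\F$ the Donaldson invariant of degree zero, reduced modulo $2$.

\begin{thm}\label{gluing}
Suppose that $Z_j$ and $X_j$ are simply connected and that $b^+(Z_j)\equiv3\pmod4$. Let $c_j\in H^2(Z_j;\Z)$ satisfy
\[
c_j\cdot S_j=\pm1,\qquad c_j^2=-\tfrac32\big(1+b^+(Z_j)\big).
\]
Put $X=Z_1\#_{\RP^3}Z_2$. There are exactly two classes $w\in H^2(X;\F)$ which agree with $c_1$ on $X_1$ and with $c_2$ on $X_2$, and for each of them
\[
\theta(X,w)=q(Z_1,c_1)\,q(Z_2,c_2).
\]
\end{thm}

Let us explain why instantons are suited to this problem. In Seiberg--Witten theory the gluing parameter at a connected sum is a circle, so a nontrivial one-dimensional moduli space is no obstruction to splitting. For $SO(3)$ instantons this parameter is three-dimensional, and a one-dimensional moduli space on a connected sum is empty. On the other hand, the nontrivial flat connection on $\RP^3$ has stabilizer $O(2)$. A sum along $\RP^3$ therefore has moduli spaces made of circles. The invariant $\theta$ is the spin bordism class of such a moduli space, and the main point is that each circle is nonbounding.

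The idea of detecting the gluing circle by its framing is Bauer's \cite{Bauer}. Spin and pin bordism classes of Seiberg--Witten moduli spaces were studied by Sasahira \cite{Sas06} and Baraglia \cite{Baraglia}. The closest earlier instanton invariants are the $2$-torsion invariants of Fintushel and Stern \cite{FStors} and their $SO(3)$ version \cite{Sas08}, for which Sasahira \cite{Sas13} proved a gluing formula along lens spaces. These also use even $b^+$, but they evaluate a class in $H^1$ of the space of connections. That class exists only when $w=w_2(X)$ \cite{AMR}, whereas our argument needs many different classes $w$. The use of zero-dimensional moduli spaces with varying $w$ follows Gompf and Mrowka \cite{GM}. All of the analysis that we need is standard and is quoted from \cite{DK,D02,MMR}.

The paper is organized as follows. Section~\ref{s:asd} fixes notation, and Section~\ref{s:cyl} collects the analytical results. Section~\ref{s:top} studies the second Stiefel--Whitney class of the index bundle. Section~\ref{s:inv} constructs $\theta$ and proves Theorem~\ref{invariant}. Section~\ref{s:glue} proves Theorem~\ref{gluing}. Section~\ref{s:ex} treats the examples and proves Theorem~\ref{main}.

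\section{The anti-self-duality equation and its linearization}\label{s:asd}

Let $X$ be a closed, oriented, simply connected $4$-manifold. We identify homology and cohomology by Poincar\'e duality. For $w\in H^2(X;\F)$, the square of an integral lift of $w$ is well defined modulo $4$, and we denote it by $w^2$. Oriented Euclidean bundles $E\to X$ of rank $3$ are classified by $w_2(E)$ and $p_1(E)$, subject to $p_1(E)\equiv w_2(E)^2\pmod 4$ \cite{DW}. We identify $E$ with its bundle of Lie algebras.

We always assume that $w_2(E)\neq0$, so that $E$ has no flat connection. Holonomy groups are connected. Hence a connection is either \emph{reducible}, meaning that it preserves a splitting $E=\R\oplus L$, or has trivial stabilizer. Let $\B^*(E)$ be the space of irreducible connections modulo automorphisms of $E$. There is a universal $SO(3)$-bundle over $\B^*(E)\times X$.

For a metric on $X$ and a connection $A$, consider the elliptic operator
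\[
\delta_A=d_A^*\oplus d_A^+\colon\ \Omega^1(E)\longrightarrow\Omega^0(E)\oplus\Omega^+(E).
\]
Its index is
\[
d(E)=-2p_1(E)-3\big(1+b^+(X)\big).
\]
An anti-self-dual (ASD) connection is \emph{regular} if $d_A^+$ is surjective. Near an irreducible regular point, the moduli space $M(E)$ of ASD connections is a manifold with tangent space $\ker\delta_A$. A bundle with a nonflat ASD connection has $p_1<0$.

\begin{defi}
A metric is \emph{good} for $E$ if every ASD connection on every bundle $E'$ with $w_2(E')=w_2(E)$ and $p_1(E')\ge p_1(E)$ is irreducible and regular.
\end{defi}

If $d(E)\le1$, the bundles $E'$ with $p_1(E')>p_1(E)$ have $d(E')\le-7$. So the generic metrics theorems and Uhlenbeck compactness give the following.

\begin{pro}[{\cite[\S\S4.3--4.4]{DK}}]\label{generic}
If $b^+(X)\ge1$, a generic metric is good. Suppose that $d(E)\le1$.
\begin{enumerate}[(i)]
\item For a good metric, $M(E)$ is a compact manifold of dimension $d(E)$ in $\B^*(E)$.
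\item If $b^+(X)\ge2$, any two good metrics are joined by a path, constant near its ends, whose parametrized moduli space is compact, is cut out transversely, and consists of irreducible connections.
\end{enumerate}
\end{pro}

When $b^+(X)\ge2$ and $d(E)=0$, the number of points of $M(E)$ modulo $2$ is therefore an invariant. This is $q(X,w_2(E))$.

\section{Analysis on manifolds with cylindrical ends}\label{s:cyl}

\subsection{Gluing}
Let $Y$ be $S^3$ or $\RP^3$ with the round metric, and let $W$ be a compact simply connected $4$-manifold with boundary $Y$. We attach an end $[0,\infty)\times Y$ to $W$ without changing the notation. We consider connections $A$ which converge exponentially to a flat connection $\alpha$ on the end. Every ASD connection of finite energy has this form in a suitable gauge. We write $p_1(A)$ for the Chern--Weil integral and $h(\alpha)$ for the dimension of the stabilizer of $\alpha$. Note that $H^1(Y;\alpha)=0$, because $\pi_1(Y)$ is finite.

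Fix a small $\epsilon>0$, and let $t$ be the coordinate on the end. We write $\delta_A^{\dec}$ for the operator $\delta_A$ from $e^{-\epsilon t}L^2_1$ to $e^{-\epsilon t}L^2$, and $\delta_A^{\gr}$ for the operator from $e^{\epsilon t}L^2_1$ to $e^{\epsilon t}L^2$. The superscripts stand for decaying and growing. We recall some facts from \cite[Chapter~3]{D02}. Both operators are Fredholm. If we put $i(A)=\ind\delta_A^{\dec}$, then
\[
\ind\delta^{\gr}_A=i(A)+h(\alpha).
\]
If $A$ is ASD and $H^*_A$ denotes the cohomology of its deformation complex, then
\[
\ker\delta_A^{\dec}=H^1_A,\qquad \coker\delta_A^{\dec}=H^0_A\oplus H^2_A,\qquad \coker\delta_A^{\gr}=H^2_A .
\]
Here $A$ is called regular if $H^2_A=0$.

Given $W_1$ and $W_2$ with oppositely oriented ends, let $W_1\cup_TW_2$ be the closed manifold with a neck of length $2T$. Let $A_j$ be a connection on $W_j$ with limit $\alpha_j$, and let $g\in\Isom(\alpha_1,\alpha_2)$ be an isomorphism of flat bundles. Cutting off near the middle of the neck gives a connection $A_1\#_gA_2$ on a bundle $E$, and
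\begin{equation}\label{additive}
p_1(E)=p_1(A_1)+p_1(A_2),\qquad d(E)=i(A_1)+i(A_2)+h(\alpha_1).
\end{equation}
We omit $g$ when it is fixed.

On $W_1\cup_TW_2$ we use norms with the weight $e^{\epsilon t}$, where $t$ runs along the whole neck from $W_1$ to $W_2$. With this weight the model operator on the cylinder is invertible, so the linear gluing theorem takes its simplest form. A \emph{stabilization} of a family of Fredholm operators $F_z$ is a family of linear maps $\psi_z$, from a fixed space $\R^k$ to the target, such that every $F_z\oplus\psi_z$ is surjective.

\begin{pro}[{\cite[\S3.3]{D02}}]\label{linear}
Let $A_{1,z}$ and $A_{2,z}$ be compact families of connections on $W_1$ and $W_2$ with identified limits. Let $\psi_1$ and $\psi_2$ be compactly supported stabilizations of $\delta^{\dec}_{A_{1,z}}$ and $\delta^{\gr}_{A_{2,z}}$. For large $T$, the operators $\delta_{A_{1,z}\#A_{2,z}}\oplus\psi_1\oplus\psi_2$ have right inverses bounded independently of $T$. Cutting off and projecting gives an isomorphism of vector bundles
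\[
\ker(\delta^{\dec}_{A_{1,z}}\oplus\psi_1)\oplus\ker(\delta^{\gr}_{A_{2,z}}\oplus\psi_2)
\ \cong\ \ker(\delta_{A_{1,z}\#A_{2,z}}\oplus\psi_1\oplus\psi_2).
\]
\end{pro}

We also need the nonlinear theorem, in the following special case.

\begin{pro}[{\cite[Chapters~4 and~5]{D02}, \cite{MMR}}]\label{nonlinear}
\leavevmode
\begin{enumerate}[(i)]
\item Let $T_n\to\infty$, and let $A^{(n)}$ be ASD connections on a fixed bundle $E$ over $W_1\cup_{T_n}W_2$. After passing to a subsequence and changing gauge, they converge away from finitely many points to ASD connections $A_j$ of finite energy on $W_j$. These live on bundles with $w_2=w_2(E)|_{W_j}$, and
\[
p_1(A_1)+p_1(A_2)\ge p_1(E).
\]
The analogous statement holds for sequences of bounded energy on a single $W$, and there the convergence is strong if no energy is lost.
\item Let $A_1$ and $A_2$ be regular ASD connections with $H^1_{A_1}=H^1_{A_2}=0$. Suppose that $A_1$ is irreducible and that $A_2$ has stabilizer $\Gamma$. For large $T$, the space $\Isom(\alpha_1,\alpha_2)/\Gamma$ embeds in the union of the moduli spaces over $W_1\cup_TW_2$. Its image consists of irreducible regular connections. The image of $g$ is represented by $A_1\#_gA_2+a_{g,T}$, where $a_{g,T}\to0$ uniformly as $T\to\infty$.
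\item If equality holds in (i) and the limits are as in (ii), then $A^{(n)}$ lies in this image for large $n$.
\end{enumerate}
\end{pro}

\subsection{The case of $\RP^3$}
From now on $\alpha$ denotes the flat connection on $\RP^3$ with holonomy $\operatorname{diag}(1,-1,-1)$. It is the only flat connection on the bundle with $w_2\ne0$. Its stabilizer is $O(2)$, so $h(\alpha)=1$.

\begin{lem}\label{two}
Let $W_1$ and $W_2$ be simply connected with boundary $\RP^3$, and let $A_1$ and $A_2$ have limit $\alpha$. Exactly two classes in $H^2(W_1\cup W_2;\F)$ restrict to the classes $w_2$ of the two given bundles. They differ by the nonzero class $\rho=[\RP^2]$. Each of them is $w_2$ of the glued bundle for exactly one of the two components of $\Isom(\alpha,\alpha)=O(2)$.
\end{lem}

\begin{proof}
Since $H^1(W_j;\F)=0$, the Mayer--Vietoris sequence shows that the kernel of restriction to $W_1\sqcup W_2$ has order two. It is generated by the coboundary of the generator of $H^1(\RP^3;\F)$, which is $\rho$. If we compose the gluing map with an automorphism $r$, then $w_2$ changes by the coboundary of the class in $H^1(\RP^3;\F)$ which obstructs lifting $r$ to $SU(2)$. Take $r=\operatorname{diag}(-1,1,-1)\in O(2)\setminus SO(2)$. The holonomy of $\alpha$ and $r$ lift to the unit quaternions $i$ and $j$. These anticommute, so the obstruction is nonzero.
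\end{proof}

Let $V$ be the disk bundle over $S^2$ with Euler number $-2$. Since $b^+(V)=b_1(V)=0$, each complex line bundle on $V$ has an ASD connection of finite energy, unique up to gauge. Let $L_0$ be the line bundle of degree one, and let $B$ be the resulting connection on $\R\oplus L_0$. It has limit $\alpha$, stabilizer $SO(2)$, and $p_1(B)=-\frac12$.

\begin{lem}\label{index}
A connection $A$ on $W$ with limit $\alpha$ has
\[
i(A)=-2p_1(A)-2-3b^+(W).
\]
In particular, $i(B)=-1$.
\end{lem}

\begin{proof}
Gluing two copies of $(V,B)$ gives a bundle with $p_1=-1$ over a negative definite manifold. By \eqref{additive}, $2i(B)+1=-1$. Now glue $(W,A)$ to $(V,B)$. This gives $i(A)=-2(p_1(A)-\frac12)-3(1+b^+(W))$.
\end{proof}

\begin{lem}\label{metrics}
We can choose metrics with cylindrical ends so that the following hold for ASD connections of finite energy with limit $\alpha$.
\begin{enumerate}[(i)]
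\item If $b^+(W)>0$, every such connection $A$ on $W$ is irreducible and regular. In particular, $i(A)\ge0$.
\item On $V$, the connection $B$ is regular, and every connection $A$ not isomorphic to $B$ has $i(A)\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
None of these connections is flat, because the manifolds are simply connected. So (i) is the generic metrics theorem, with the metric varied in a compact set.

For (ii), start with the Eguchi--Hanson metric on $V$, which is conformal to an asymptotically cylindrical one. It is hyperk\"ahler, so the Weitzenb\"ock formula makes any element of $H^2_B$ parallel, and hence zero. The condition $H^2_B=0$ is open. It therefore survives when we make the end exactly cylindrical far out and then perturb slightly so that all irreducible connections become regular. These have $i\ge0$. A reducible connection with limit $\alpha$ comes from a line bundle of odd degree $k$, and it has $i=k^2-2$ by Lemma~\ref{index}. For $k=\pm1$ it is $B$.
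\end{proof}

\section{Topological preliminaries}\label{s:top}

\subsection{A relative Stiefel--Whitney number}
Let $\Sigma$ be a compact oriented surface, and let $F=\{F_z\}_{z\in\Sigma}$ be a family of real Fredholm operators of index $0$ or $1$ with oriented determinant line. We call $F$ \emph{admissible} if $F_z$ is surjective for all $z\in\partial\Sigma$.

Choose a stabilization $\psi$, and let $K$ be the vector bundle $\ker(F\oplus\psi)$. Over $\partial\Sigma$ there is an exact sequence
\[
0\to\ker F\to K\to\R^k\to0,
\]
in which $\ker F$ is either zero or an oriented line bundle. This determines a trivialization $\tau$ of $K|_{\partial\Sigma}$ up to homotopy.

\begin{defi}
For an admissible family, put $\omega(F)=\langle w_2(K,\tau),[\Sigma,\partial\Sigma]\rangle\in\F$.
\end{defi}

Enlarging $\psi$ adds a trivial summand to the pair $(K,\tau)$, so $\omega(F)$ does not depend on $\psi$. It is also unchanged if the orientation of the determinant line is reversed. It is additive when two families are glued along boundary circles. It is zero if every $F_z$ is surjective. If $\Sigma$ is closed, then $\omega(F)=\langle w_2(\ind F),[\Sigma]\rangle$.

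\begin{lem}\label{omegaglue}
Let $\{A_z\}$ be a family of connections on $W_1$ with limit $\alpha$, parametrized by a disk $D$. Suppose that $\delta^{\dec}_{A_z}$ is invertible for $z\in\partial D$. Let $A'$ be a regular ASD connection on $W_2$ with limit $\alpha$ and with $i(A')\in\{-1,0\}$. Then, for large $T$, the family $\delta_{A_z\#A'}$ is admissible and
\[
\omega(\delta_{A_z\#A'})=\omega(\delta^{\dec}_{A_z}).
\]
\end{lem}

\begin{proof}
Choose a compactly supported stabilization $\psi$ of $\delta^{\dec}_{A_z}$ which vanishes near $\partial D$, and let $K_1$ be the kernel bundle. The operator $\delta^{\gr}_{A'}$ is surjective, and its kernel $\ell$ has dimension $0$ or $1$. Proposition~\ref{linear} identifies the kernel bundle of $\delta_{A_z\#A'}\oplus\psi$ with $K_1\oplus\ell$.

Over $\partial D$ we have $\psi=0$, so $\delta_{A_z\#A'}$ is itself surjective. There the identification is the direct sum of the identity of $K_1=\R^k$ and an isomorphism $\ell\to\ker\delta_{A_z\#A'}$. It therefore matches the boundary trivializations. The constant summand $\ell$ does not contribute to $w_2$.
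\end{proof}

\subsection{The index bundle of the deformation operator}

\begin{pro}\label{wtwo}
Let $X$ be closed and simply connected with indefinite intersection form. Let $\Sigma$ be a closed connected oriented manifold of dimension one or two, and let $\E\to\Sigma\times X$ be an $SO(3)$-bundle with a family of connections on the slices $\{z\}\times X$. Write $E$ for its restriction to a slice and $\E_x$ for its restriction to $\Sigma\times\{x\}$. Then the index bundle $\ind\delta\in KO(\Sigma)$ is orientable. If $\Sigma$ is a surface, then
\[
\langle w_2(\ind\delta),[\Sigma]\rangle=\big(p_1(E)+1+b^+(X)\big)\,\langle w_2(\E_x),[\Sigma]\rangle .
\]
\end{pro}

\begin{proof}
We adapt the method of Donaldson's proof of orientability \cite{D87}.

Suppose first that $b^+(X)$ is odd. Then $X$ has an almost complex structure \cite[\S1.4]{GS}. The symbol of $\delta$ is the real symbol underlying that of
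\[
\bar\partial^*\oplus\bar\partial\colon\ \Omega^{0,1}(E\otimes\mathbb C)\to\Omega^{0,0}(E\otimes\mathbb C)\oplus\Omega^{0,2}(E\otimes\mathbb C).
\]
So $\ind\delta$ underlies a complex virtual bundle $I$. Hence it is orientable, and its class $w_2$ is the reduction of $c_1(I)$.

Let $\Sigma$ be a surface. We have $\operatorname{ch}(\E\otimes\mathbb C)=3+p_1(\E)$ on $\Sigma\times X$. The index theorem for families \cite{AS} gives
\[
\langle c_1(I),[\Sigma]\rangle=\pm\tfrac12\,\langle p_1(\E)\,c_1(X),[\Sigma\times X]\rangle .
\]
Let $c$ be an integral lift of $w_2(E)$, let $s$ generate $H^2(\Sigma;\Z)$, and let $e\in\{0,1\}$ represent $\langle w_2(\E_x),[\Sigma]\rangle$. Since $H^1(X;\F)=0$, the class $c+es$ lifts $w_2(\E)$. Thus $p_1(\E)\equiv(c+es)^2\pmod4$. It follows that
\[
\langle c_1(I),[\Sigma]\rangle\equiv e\,\big(c\cdot c_1(X)\big)\equiv e\,c^2\equiv e\,p_1(E)\pmod2 .
\]

Now suppose that $b^+(X)$ is even. Form $X'=X\#(S^2\times S^2)$ at the point $x$, and extend $\E$ over the new summand as the pullback of $\E_x$. We compare $X'$ with $X=X\#S^4$ using Proposition~\ref{linear}. On each of the two summands $S^2\times S^2$ and $S^4$, the family is the untwisted operator $d^*\oplus d^+$ tensored with $\E_x$. The indices of these two untwisted operators differ by $-1$. Therefore
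\[
\ind\delta_{X'}=\ind\delta_X-[\E_x]\quad\text{in }KO(\Sigma).
\]
The result follows from the first case, applied to $X'$.
\end{proof}

The class $\ind\delta$ depends only on $\E$, so the proposition also applies when the metric varies with $z$.

\section{Construction of the invariant and its invariance}\label{s:inv}

Let $X$ and $w$ be as in Theorem~\ref{invariant}. Let $E$ be the bundle with
\[
w_2(E)=w,\qquad p_1(E)=-2-\tfrac32b^+(X).
\]
Then $d(E)=1$. Since $b^+(X)\equiv2\pmod4$, the number $p_1(E)$ is odd, and in particular $w\ne0$. Also $p_1(E)+1+b^+(X)$ is even.

The proof of Proposition~\ref{wtwo} for even $b^+$ uses only that $X\#(S^2\times S^2)$ is indefinite, so the proposition applies to $X$. It shows that the determinant line of $\delta$ on $\B^*(E)$ is orientable, and we fix an orientation. It also shows that
\begin{equation}\label{closedzero}
\omega(\delta)=0\quad\text{for every map of a closed oriented surface to }\B^*(E).
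\end{equation}

Choose a good metric. Then $M=M(E)$ is a finite union of oriented circles. Write $|M|$ for the number of components. Suppose that $M$ is null-homologous in $\B^*(E)$. Then there is a compact oriented surface $\Sigma$ with $\partial\Sigma=M$, and a map $\Sigma\to\B^*(E)$ extending the inclusion. The pullback of $\delta$ to $\Sigma$ is admissible. We write $\omega(\Sigma)$ for its invariant.

\begin{defi}
If $M$ is null-homologous, put
\[
\theta(X,w)=|M|+\omega(\Sigma)\in\F .
\]
Otherwise put $\theta(X,w)=0$.
\end{defi}

\begin{rmk}
The second case does not occur when $w\ne w_2(X)$, because $\B^*(E)$ is then simply connected \cite{AMR}. We will not need this fact. By \eqref{closedzero}, the index bundle has a spin structure along $\Sigma$. It induces one on $TM$, and $\theta$ is the class of $M$ in $\Omega_1^{\mathrm{spin}}=\Z/2$.
\end{rmk}

\begin{pro}\label{welldefined}
The element $\theta(X,w)$ does not depend on $\Sigma$ or on the good metric.
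\end{pro}

\begin{proof}
Two choices of $\Sigma$ glue to a closed oriented surface. So independence of $\Sigma$ follows from \eqref{closedzero} and additivity.

Let $M_0$ and $M_1$ be the moduli spaces of two good metrics. Let $C\subset\B^*(E)\times[0,1]$ be the parametrized moduli space given by Proposition~\ref{generic}. It is a compact oriented surface with boundary $M_1-M_0$. Hence $M_0$ is null-homologous if and only if $M_1$ is.

The derivative of the equation in the direction of the path is a stabilization of $\delta$ over $C$, with $k=1$. It vanishes near $\partial C$, and its kernel bundle is $TC$. The boundary trivialization consists of a vector field tangent to $\partial C$ and a normal vector field. So $\omega(C)$ is the relative Euler number of $TC$ modulo $2$:
\[
\omega(C)=\chi(C)=|M_0|+|M_1|\quad\text{in }\F .
\]
If $\Sigma$ bounds $M_0$, then $\Sigma\cup C$ bounds $M_1$, and
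\[
|M_1|+\omega(\Sigma\cup C)=|M_0|+\omega(\Sigma).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{invariant}]
By Proposition~\ref{welldefined}, $\theta$ is invariant under orientation-preserving diffeomorphisms. The vanishing statement is Donaldson's dimension count \cite[\S9.3]{DK}.

Let $X=N_1\#N_2$, with $w$ nonzero on both summands. Give each summand with $b^+>0$ a generic metric, and stretch the neck. Suppose that, for arbitrarily long necks, there are ASD connections on bundles with $w_2=w$ and $p_1\ge p_1(E)$. By Proposition~\ref{nonlinear}(i) and removal of singularities, we obtain ASD connections on bundles $E_j\to N_j$ with $w_2(E_j)\ne0$ and
\[
d(E_1)+d(E_2)+3\le d(E)=1 .
\]
These connections are not flat. If $b^+(N_j)>0$, then $d(E_j)\ge0$ by genericity. If $b^+(N_j)=0$, then $p_1(E_j)\le-1$, so $d(E_j)\ge-1$. At least one summand has $b^+>0$, so the left side is at least $2$. This is a contradiction.

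Thus a metric with a long neck is good and has empty moduli space, and $\theta(X,w)=0$.
\end{proof}

\section{The gluing formula}\label{s:glue}

In this section we prove Theorem~\ref{gluing}. We have $Z_j=X_j\cup V$ and $X=X_1\cup X_2$. Moreover $X$ is simply connected, and
\[
b^+(X)=b^+(Z_1)+b^+(Z_2)\equiv2\pmod4 .
\]
Fix metrics on $X_1$, $X_2$ and $V$ as in Lemma~\ref{metrics}.

Let $L_j\to Z_j$ be the line bundle with Chern class $c_j$. Since $c_j\cdot S_j=\pm1$, the bundle $\R\oplus L_j$ restricts to $\R\oplus L_0$ on $V$. Over $X_j$ it has a reducible connection $A_j^0$ which equals $\alpha$ on the end, and
\[
p_1(A^0_j)=c_j^2+\tfrac12,\qquad i(A_j^0)=0 .
\]
The second equality is Lemma~\ref{index}. By Lemma~\ref{two}, gluing $A_1^0$ to $A_2^0$ produces both of the classes $w$ in the statement, on bundles with
\[
p_1=c_1^2+c_2^2+1=-2-\tfrac32b^+(X).
\]
So $\theta(X,w)$ is defined. Fix one of these classes, and let $E$ be the corresponding bundle.

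Let $\M_j$ be the set of isomorphism classes of ASD connections $A$ of finite energy on $X_j$, on bundles with $w_2=c_j|_{X_j}\bmod 2$, such that $i(A)=0$. All of them have limit $\alpha$. They are irreducible and regular, so $\M_j$ is discrete. By Lemma~\ref{index}, a loss of energy would give a limit with $i<0$, so $\M_j$ is compact. Hence it is finite.

\subsection{The moduli spaces}

\begin{lem}\label{count}
We have $|\M_j|\equiv q(Z_j,c_j)\pmod2$.
\end{lem}

\begin{proof}
The bundle $\R\oplus L_j$ has $d=0$. Stretch the neck in $X_j\cup V$, and consider ASD connections on bundles with $w_2=c_j\bmod2$ and $p_1\ge c_j^2$. By Proposition~\ref{nonlinear}(i) and \eqref{additive}, any limit $(A,A')$ satisfies
\[
i(A)+i(A')+1\le0 .
\]
Equality holds only if the bundle is $\R\oplus L_j$ and no energy is lost. Lemma~\ref{metrics} forces equality, with $A\in\M_j$ and $A'=B$.

We now apply parts (ii) and (iii) of Proposition~\ref{nonlinear}. For each $A\in\M_j$ the space of gluing parameters is $O(2)/SO(2)$. By Lemma~\ref{two}, exactly one of its two points gives the bundle $\R\oplus L_j$. So for a long neck the metric is good, and $M(\R\oplus L_j)$ is in bijection with $\M_j$.
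\end{proof}

\begin{lem}\label{circles}
For large $T$, the metric on $X_1\cup_TX_2$ is good for $E$, and $M(E)$ consists of one circle for each pair $(A_1,A_2)\in\M_1\times\M_2$. This circle is parametrized by a component of $\Isom(\alpha,\alpha)$.
\end{lem}

\begin{proof}
This time any limit satisfies $i(A_1)+i(A_2)+1\le1$. By Lemma~\ref{metrics}, equality holds and $A_j\in\M_j$. The space of gluing parameters is $O(2)$. By Lemma~\ref{two}, exactly one of its components gives the class $w$. Now apply Proposition~\ref{nonlinear}.
\end{proof}

\subsection{The spin structure on a gluing circle}
We will bound each of these circles by a disk. For $\varphi\in\R/2\pi\Z$, let $u_\varphi$ be the automorphism of $\R\oplus L_1$ which is multiplication by $e^{i\varphi}$ on $L_1$. It fixes $A_1^0$. On the end, these automorphisms run once through the identity component of the stabilizer of $\alpha$.

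\begin{lem}\label{represent}
Each element of $\M_1$ is represented by a connection $A_1$ on $(\R\oplus L_1)|_{X_1}$ such that $A_1-A_1^0$ decays exponentially.
\end{lem}

\begin{proof}
Choose an isomorphism between the flat limit of the given connection and that of $A_1^0$. We must extend it over $X_1$.

The first obstruction lies in $H^2(X_1,\partial X_1;\F)$. It maps to zero in $H^2(X_1;\F)$, because the two bundles have the same $w_2$. So it is the coboundary of a class in $H^1(\RP^3;\F)$. As in the proof of Lemma~\ref{two}, we can remove it by composing with an element of $O(2)$.

Since $\pi_2(SO(3))=0$, the only other obstruction lies in $H^4(X_1,\partial X_1;\Z)=\Z$. It is detected by the difference of the Chern--Weil integrals. This difference vanishes by Lemma~\ref{index}, since both connections have $i=0$.
\end{proof}

For such a connection $A_1$, define a family parametrized by the unit disk $D$ by
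\begin{equation}\label{cone}
A_z=(1-r)A_1^0+r\,u_\varphi(A_1),\qquad z=re^{i\varphi}.
\end{equation}
Each $A_z$ has limit $\alpha$. For $z\in\partial D$, the operator $\delta^{\dec}_{A_z}$ is conjugate to $\delta^{\dec}_{A_1}$, and so it is invertible.

\begin{pro}\label{key}
The family \eqref{cone} satisfies $\omega(\delta^{\dec}_{A_z})=0$.
\end{pro}

\begin{proof}
We close up the family using $Z_1$. Glue $A_z$ to the connection $B$ on $V$ by an isomorphism which respects the splittings. This gives connections $A_z\#B$ on $\R\oplus L_1\to Z_1$. By Lemma~\ref{omegaglue},
\[
\omega(\delta^{\dec}_{A_z})=\omega(\delta_{A_z\#B}).
\]

The automorphisms $u_\varphi$ fix $B$. So along $\partial D$ we have $A_z\#B=u_\varphi(A_1\#B)$. Using $u_\varphi$ to identify these connections, we obtain an $SO(3)$-bundle with a family of connections over $S^2\times Z_1$, where $S^2=D/\partial D$. A stabilization which vanishes near $\partial D$ descends to $S^2$. Its kernel bundle over $S^2$ is obtained from the one over $D$ by means of the boundary trivialization. Therefore
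\[
\omega(\delta_{A_z\#B})=\langle w_2(\ind\delta),[S^2]\rangle .
\]

The manifold $Z_1$ is indefinite. By Proposition~\ref{wtwo}, the right side is a multiple of
\[
c_1^2+1+b^+(Z_1)=-\tfrac12\big(1+b^+(Z_1)\big).
\]
This number is even, because $b^+(Z_1)\equiv3\pmod4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gluing}]
Take $T$ large, and let $\gamma\subset M(E)$ be the circle corresponding to $(A_1,A_2)$ in Lemma~\ref{circles}. Represent $A_1$ as in Lemma~\ref{represent}, and fix a gluing parameter $g$ in the component which parametrizes $\gamma$.

The connections $A_z\#_gA_2$ are irreducible, because they agree with $A_2$ on a large compact part of $X_2$. So they define a map $D\to\B^*(E)$. By Lemma~\ref{omegaglue} and Proposition~\ref{key}, this disk is admissible and has $\omega=0$.

For $z=e^{i\varphi}$, the connection $A_z\#_gA_2$ is gauge equivalent to $A_1\#_{gu_\varphi}A_2$. So the boundary of the disk runs once through the approximate solutions associated with $\gamma$. Join each approximate solution to the corresponding ASD connection by a straight segment. This gives an annulus from the boundary of the disk to $\gamma$.

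The correction terms tend to zero uniformly by Proposition~\ref{nonlinear}(ii). So they change $\delta$ by operators of small norm in the weighted spaces. By the uniform bound in Proposition~\ref{linear}, $\delta$ is surjective at every point of the annulus. In particular, the annulus lies in $\B^*(E)$ and has $\omega=0$.

Thus each component of $M(E)$ bounds a disk with $\omega=0$. By Lemmas~\ref{circles} and~\ref{count},
\[
\theta(X,w)=|M(E)|=|\M_1|\,|\M_2|=q(Z_1,c_1)\,q(Z_2,c_2).\qedhere
\]
\end{proof}

\section{Examples}\label{s:ex}

\subsection{Elliptic surfaces}
Let $m\ge1$, and let $Z=E(2m)$ be the simply connected elliptic surface without multiple fibers which has Euler characteristic $24m$. It is spin, with $b^+=4m-1$ and $b^-=20m-1$. Let $f$ be the class of a fiber. A section has intersection number one with $f$.

The surface contains an $E_8$-plumbing disjoint from a regular fiber \cite[Chapters~7 and~8]{GS}. Let $S$ be one of the spheres of this plumbing. Then $S^2=-2$ and $S\cdot f=0$. An adjacent sphere meets $S$ transversely in one point. So the complement of $S$ is simply connected, and $S$ and $f$ are linearly independent modulo $2$. Put
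\begin{align*}
\W(Z)&=\{w\in H^2(Z;\F)\mid w\cdot S=w\cdot f=1,\ \ w^2\equiv2m\!\!\pmod4\},\\
U(Z)&=\{x\in H^2(Z;\F)\mid x\cdot S=x\cdot f=0\}.
\end{align*}

\begin{lem}\label{odd}
Each $w\in\W(Z)$ has an integral lift $c$ with $c\cdot S=\pm1$ and $c^2=-6m$. Moreover, $q(Z,w)=1$.
\end{lem}

\begin{proof}
Start with any lift $c$. Add an even multiple of a section to arrange that $c\cdot f=1$. Then add an even multiple of $S$ to arrange that $c\cdot S=\pm1$. Finally, adding $2kf$ changes $c^2$ by $4k$ and does not change $c\cdot S$. This proves the first claim.

The Donaldson series of $E(n)$, for $n\ge2$, is $\exp(Q/2)\sinh^{n-2}(f)$, where $Q$ is the intersection form \cite{FSrat,KM}. By the structure theorem \cite{KM}, the series for the class $c$ is obtained by multiplying each term $e^K$ by $(-1)^{(c^2+K\cdot c)/2}$. Since $c\cdot f$ is odd, the result for $n=2m$ is
\[
\pm\exp(Q/2)\cosh^{2m-2}(f).
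\]
Its constant term is $\pm1$. This term is the invariant of degree zero plus half the invariant of the point class. The latter vanishes, because the dimensions of the moduli spaces are divisible by $8$ when $c^2=-6m$. So the invariant of degree zero is $\pm1$.
\end{proof}

\begin{lem}\label{span}
The set $\W(Z)$ is nonempty, and the differences of its elements span $U(Z)$.
\end{lem}

\begin{proof}
Choose $w$ with $w\cdot S=w\cdot f=1$. Its square is even, and adding $f$ changes the square by $2$. So we may assume that $w\in\W(Z)$.

For $x\in U(Z)$, put $\kappa(x)=w\cdot x+\frac12x^2\in\F$. Then $w+x\in\W(Z)$ if and only if $\kappa(x)=0$. We have
\[
\kappa(x+y)=\kappa(x)+\kappa(y)+x\cdot y,\qquad \kappa(f)=1 .
\]
The class $f$ lies in $U(Z)$ and is orthogonal to it. So for every $x\in U(Z)$, one of $x$ and $x+f$ is a zero of $\kappa$.

The subspace $U(Z)$ has codimension two, so the pairing on it is nonzero. Hence there are zeros $x$ and $y$ with $x\cdot y=1$, and then $x+y+f$ is also a zero. Thus the span of the zeros contains $f$, and therefore all of $U(Z)$.
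\end{proof}

\subsection{Irreducibility}
Given $N\ge2$, write $N=m_1+m_2$ with $m_j\ge1$. Let $Z_j=E(2m_j)$, with the sphere $S_j$ and the fiber class $f_j$ as above, and put
\[
X=Z_1\#_{\RP^3}Z_2 .
\]
Let $\W\subset H^2(X;\F)$ be the set of classes which agree on $X_1$ with an element of $\W(Z_1)$ and on $X_2$ with an element of $\W(Z_2)$. By Theorem~\ref{gluing} and Lemma~\ref{odd},
\begin{equation}\label{nonzero}
\theta(X,w)=1\qquad\text{for all }w\in\W .
\end{equation}
By Lemma~\ref{two}, the set $\W$ is invariant under addition of $\rho=[\RP^2]$. Every $w\in\W$ is nonzero on $\RP^3$, so $w\cdot\rho=1$. By Lemma~\ref{span}, $\W$ has more than two elements.

\begin{lem}\label{isotropic}
The intersection pairing vanishes on the subspace $\W^\perp\subset H_2(X;\F)$.
\end{lem}

\begin{proof}
Let $u\in\W^\perp$. Since $\W$ is invariant under addition of $\rho$, we have $u\cdot\rho=0$. By the Mayer--Vietoris sequence, $u=u_1+u_2$ with $u_j\in H_2(X_j;\F)$. We may regard $u_j$ as a class in $Z_j$.

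We have $w_1\cdot u_1+w_2\cdot u_2=0$ for all $w_1\in\W(Z_1)$ and $w_2\in\W(Z_2)$. So $u_j$ is orthogonal to every difference of elements of $\W(Z_j)$. By Lemma~\ref{span}, it lies in $U(Z_j)^\perp$, which is spanned by $S_j$ and $f_j$. The pairing vanishes modulo $2$ on this span. If $u'=u_1'+u_2'$ is another element of $\W^\perp$, it follows that $u\cdot u'=u_1\cdot u_1'+u_2\cdot u_2'=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We take $X_N=X$. This manifold is simply connected, with
\[
b^+=4N-2,\qquad b^-=20N-4,\qquad \chi=24N-4,\qquad \sigma=2-16N .
\]
In particular, $\chi=\frac32|\sigma|-1$. The signature is not divisible by $8$, so the intersection form is odd. The homeomorphism type then follows from Freedman's theorem \cite{Freedman}. A closed simply connected almost complex $4$-manifold has odd $b^+$. Since $b^+$ and $b^-$ are both even, $X$ has no almost complex structure for either orientation.

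Suppose that $X=N_1\#N_2$. Then there is an orthogonal decomposition
\[
H^2(X;\F)=H_1\oplus H_2,\qquad H_j=H^2(N_j;\F).
\]
By \eqref{nonzero} and Theorem~\ref{invariant}, we have $\W\subset H_1\cup H_2$.

Choose $w\in\W$ different from both components of $\rho$ in this decomposition. After relabeling, we may assume that $w\in H_1$. The class $w+\rho$ also lies in $\W$. If it were in $H_2$, then $w$ would be the first component of $\rho$. So $w+\rho\in H_1$, and hence $\rho\in H_1$.

Every element of $\W$ pairs nontrivially with $\rho$, so no element of $\W$ lies in $H_2$. Thus $\W\subset H_1$, and $H_2\subset\W^\perp$. By Lemma~\ref{isotropic}, the pairing vanishes on $H_2$. But this pairing is nondegenerate, so $H_2=0$. Since $N_2$ is simply connected, it is a homotopy sphere. Therefore $X$ is irreducible.
\end{proof}

\end{document}
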